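\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{ques}[theo]{Questions}
\newtheorem{rema}[theo]{Remark}

\def \P {{\bf P}}
\def \A {{\bf A}}
\def \G {{\bf G}}
\def \Z {{\bf Z}}
\def \Q {{\bf Q}}
\def \F {{\bf F}}
\def \bK {{\bf K}}
\def \bL {{\bf L}}
\def \bp {{\bf p}}
\def \calo {{\mathcal O}}
\def \calh {{\mathcal H}}
\def \calp {{\mathcal P}}
\def \m {{\mathfrak m}}
\def \an {{\rm an}}
\def \ev {{\rm ev}}

\title[Uniformity of $R$-equivalence]{On the uniformity of $R$-equivalence over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\small{\sc Abstract.} By a theorem of Koll\'ar, a smooth projective rationally connected variety over a $p$-adic field has finitely many $R$-equivalence classes. His proof rests on compactness and gives no control when the variety degenerates. We show that in every algebraic family of such varieties the number of classes is bounded and $R$-equivalence is a semi-algebraic relation, although the rational curves involved may have unbounded degree. Moreover, a smooth Fano variety of dimension $n$ over a finite extension $K$ of $\Q_p$ has at most $p^{c[K:\Q_p]}$ classes, where $c$ depends only on $n$. Growth of this kind does occur.}

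\section{Introduction}

Let $k$ be a field and $X$ a projective $k$-variety. Manin \cite{manin} defined {\em $R$-equivalence} on $X(k)$ as the equivalence relation generated by $\gamma(0)\sim\gamma(\infty)$, where $\gamma$ runs over the $k$-morphisms $\P^1\to X$. Suppose that $k$ is a $p$-adic field, that is, a finite extension of $\Q_p$, and that $X$ is smooth and rationally connected. Koll\'ar \cite{kollocal} proved that the classes are then open in the compact space $X(k)$, so that $X(k)/R$ is finite.

We study how uniform this finiteness is. By a {\em family of rationally connected varieties} we mean a smooth projective morphism $f:X\to B$ of varieties whose geometric fibres are rationally connected. The fibre over $b$ is denoted by $X_b$.

When $R$-equivalence can be computed by descent, as Colliot-Th\'el\`ene and Sansuc did for tori \cite{requ}, the number of classes is bounded by the order of a Galois cohomology group. No such description is available in general (see \cite{ctsurvey}, Section 10). For fibres with smooth, separably rationally connected reduction there is the work of Koll\'ar and Szab\'o \cite{kolsz} and the specialization theorem of Koll\'ar (\cite{kolspec}, Theorem 2). For arbitrary families Koll\'ar showed that $b\mapsto |X_b(k)/R|$ is upper semicontinuous (\cite{kolspec}, Theorem 3), and Pirutka \cite{pir} proved by descent that it is locally constant for certain families of geometrically rational varieties.

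Semicontinuity yields a bound on compact subsets of $B(k)$. But $B(k)$ is rarely compact, and no statement that is local on $B(k)$ says what happens as $X_b$ approaches a singular variety. These results therefore leave open the following questions, even for Fano hypersurfaces of given degree and dimension.

\begin{ques}\label{ques} Let $f:X\to B$ be a family of rationally connected varieties over a $p$-adic field $k$.
\begin{enumerate}
\item Is $|X_b(k)/R|$ bounded for $b\in B(k)$?
\item Is $R$-equivalence in the fibres a semi-algebraic relation?
\end{enumerate}
\end{ques}

Here a set of $k$-points of a variety is {\em semi-algebraic} if on each affine open subset it is a finite Boolean combination of sets defined by conditions $g\in k^{\times n}$, with $g$ a regular function. If the degrees of the curves needed to join equivalent points were bounded, Macintyre's theorem \cite{mac} would answer (2). We shall see that they are not bounded. Both questions nevertheless have a positive answer.

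\begin{theo}\label{main1}
Let $f:X\to B$ be a family of rationally connected varieties over a $p$-adic field $k$. There are finite partitions into semi-algebraic sets
$$B(k)=\coprod_i B_i,\qquad \{x\in X(k)\mid f(x)\in B_i\}=\coprod_j X_{ij}$$
such that for every $b\in B_i$ the sets $X_{ij}\cap X_b(k)$ are exactly the $R$-equivalence classes of $X_b(k)$. Moreover, for $b,b'\in B_i$ there are bijections $X_b(K)/R\cong X_{b'}(K)/R$ for all finite extensions $K|k$, functorial in $K$.
\end{theo}

The method also allows the field to vary.

\begin{theo}\label{main2}
For every $n$ there is a constant $c(n)$ such that for every prime $p$, every finite extension $K|\Q_p$ and every smooth Fano variety $X$ of dimension $n$ over $K$ we have
$$|X(K)/R|\leq p^{c(n)[K:\Q_p]}.$$
\end{theo}

Semi-algebraicity has the following consequence.

\begin{cor}\label{cordens}
Let $2\leq d\leq n$ and $r\geq 0$. Consider the forms of degree $d$ in $n+1$ variables over $\Z_p$ that define a smooth hypersurface over $\Q_p$ with exactly $r$ classes for $R$-equivalence. Their Haar measure is a rational number, and for $r$ large there are no such forms.
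\end{cor}

The next example shows that the bound of Theorem \ref{main2} has the right shape for unramified $K$ and $n\geq 10$, and it justifies what was said above about degrees.

\begin{prop}\label{example}
Let $k$ be a $p$-adic field with residue field $\F_q$. There is a pencil $(X_t)$ of sextic hypersurfaces in $\P^{11}_k$ with the following properties.
\begin{enumerate}
\item For all small $t\neq 0$ the Fano variety $X_t$ is smooth and $|X_t(k)/R|\geq q+1$.
\item There are base points $x,x'$ of the pencil and a sequence $t_n\to 0$ such that $x$ and $x'$ are $R$-equivalent on each $X_{t_n}$, but the least total degree of a chain of $k$-rational curves joining them tends to infinity.
\end{enumerate}
\end{prop}

The proofs combine two tools. The first, in Section \ref{secglue}, produces a rational curve from local analytic maps on the Berkovich line that agree only up to $R$-equivalence. It is modelled on gluing in Oka theory \cite{gromov} and on field patching \cite{hhk}; the device of cutting at points of type 3 is taken from Mehmeti \cite{meh}. The second, in Section \ref{seccong}, is a variant of Denef's multiplicative residues and of his Tameness Theorem \cite{denefak}. In Section \ref{secgen} we use them to prove a general statement over complete valued fields, from which the results above are deduced in Section \ref{secpadic}.

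\section{Preliminaries}

A variety is a separated scheme of finite type over a field. From now on $k$ is either a $p$-adic field or $\Q$. We call a field $K\supset k$ {\em admissible} if it is complete for a non-archimedean absolute value with countable value group and residue characteristic $p>0$, normalized by $|p|=1/2$. If $k$ is $p$-adic, we require that this absolute value induces the $p$-adic topology on $k$. If $k=\Q$, the prime $p$ varies with $K$. Extensions of admissible fields are understood to be isometric.

We write $\calp_K$ for the Berkovich projective line over $K$. The completed residue fields $\calh(x)$ of its points are again admissible. An analytic map $g$ from a neighbourhood of $x$ to a $K$-variety $T$ has a value $g(x)\in T(\calh(x))$.

Let $X$ be a smooth projective rationally connected variety over a field of characteristic 0. A morphism $\gamma:\P^1\to X$ is {\em very free} if $\gamma^*T_X$ is ample. The very free morphisms of bounded degree form a smooth quasi-projective variety $M$, and evaluation at $0$ and $\infty$ is a smooth morphism $(\ev_0,\ev_\infty):M\to X\times X$ (\cite{kolbook}, II.3.5). The next lemma concerns large fields; these include all fields that are henselian for a nontrivial valuation.

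\begin{lemma}[Koll\'ar]\label{kollar}
If the base field is large and $x,x'$ are $R$-equivalent rational points of $X$, possibly equal, there is a very free $\gamma$ over the base field with $\gamma(0)=x$ and $\gamma(\infty)=x'$.
\end{lemma}

This is (\cite{kolspec}, Theorem 23), applied to two distinct points of $X\times\P^3$ above $x$ and $x'$. Taking $x=x'$, we see that $R$-equivalence classes over an admissible field are open. We also obtain:

\begin{cor}\label{loops}
Let $f:X\to B$ be a family of rationally connected varieties over $k$. There is an integer $l$ such that for every admissible $K$ and every $\xi\in X(K)$ the fibre through $\xi$ contains a very free $\gamma$ over $K$ of degree at most $l$ with $\gamma(0)=\gamma(\infty)=\xi$.
\end{cor}

\begin{proof}
Otherwise choose a counterexample $(K_l,\xi_l)$ for each $l$. A nonprincipal ultraproduct of the $K_l$ is henselian, so the lemma gives a curve through the point $(\xi_l)$. This curve comes from curves of one fixed degree over infinitely many of the $K_l$, a contradiction.
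\end{proof}

We need two standard facts about analytic maps. Let $K$ be admissible.

\begin{lemma}\label{germ}
Let $T\to T'$ be a smooth morphism of $K$-varieties and $g'$ a germ of analytic map to $T'$ at $x\in\calp_K$. The values $g(x)$ of the germs $g$ that lift $g'$ to $T$ are dense in the fibre of $T(\calh(x))\to T'(\calh(x))$ over $g'(x)$. In particular, $g'$ lifts if $g'(x)$ does.
\end{lemma}

\begin{proof}
The local ring at $x$ is henselian, and its residue field is a henselian valued field dense in $\calh(x)$ (\cite{berk}, Theorems 2.1.5 and 2.3.3, Proposition 2.4.3). Apply the implicit function theorem over the residue field, then Hensel's lemma over the local ring.
\end{proof}

\begin{lemma}\label{tube}
Let $V$ be a strictly affinoid domain in $\calp_K$, let $Y$ be a smooth quasi-projective $K$-variety and $g:V\to Y^{\an}$ a morphism. There is a $V$-isomorphism from a neighbourhood of the zero section of $g^*T_Y$ onto a neighbourhood of the graph of $g$ in $V\times Y^{\an}$. It can be chosen to carry the zero section to the graph, with the identity as derivative along the fibres.
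\end{lemma}

\begin{proof}
This is a form of Kiehl's theorem on tubular neighbourhoods \cite{kiehl}. Note first that a morphism of smooth separated $V$-spaces which is \'etale along a section is an open immersion near that section. Indeed, it is a local isomorphism at the points of the section (\cite{berk}, Theorem 3.4.1), and the section is compact.

By Jouanolou's trick there is a torsor $\tilde Y\to Y$ under a vector bundle with $\tilde Y$ closed in some $\A^N$. Lift $g$ to $\tilde g:V\to\tilde Y^{\an}$. After translation by $-\tilde g$, a linear retraction $\calo_V^N\to\tilde g^*T_{\tilde Y}$ gives a map $V\times\tilde Y^{\an}\to\tilde g^*T_{\tilde Y}$ that is \'etale along the graph of $\tilde g$. Restrict its local inverse to a subbundle that maps isomorphically onto $g^*T_Y$, and project to $V\times Y^{\an}$. The resulting map is \'etale along the zero section and has the required properties.
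\end{proof}

Thus the maps $V\to Y^{\an}$ near $g$ are parametrized by a ball in the Banach space $\Gamma(V,g^*T_Y)$. In these charts, composition with a morphism of varieties and restriction to an affinoid subdomain are given by convergent power series, with the evident linear terms.

\section{A gluing theorem}\label{secglue}

In this section $K$ is admissible and $X$ is a smooth projective rationally connected $K$-variety. We show that an $R$-equivalence class which varies analytically along the line takes the same value at $0$ and at $\infty$.

\begin{theo}\label{glue}
Let $(V_i)$ be an open cover of $\calp_K$ and let $g_i:V_i\to X^{\an}$ be analytic maps. Assume that $g_i(x)$ and $g_j(x)$ are $R$-equivalent in $X(\calh(x))$ for all $i,j$ and all $x\in V_i\cap V_j$. If $0\in V_i$ and $\infty\in V_j$, then $g_i(0)$ and $g_j(\infty)$ are $R$-equivalent in $X(K)$.
\end{theo}

\begin{proof}
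{\em Step 1: cutting the line.} The topology of $\calp_K$ has a basis of sets defined by finitely many inequalities $|P|<r$ or $|P|>r$, with $P\in K[z]$ irreducible and $r>0$. By compactness we can cover $\calp_K$ by finitely many such sets, each of which remains inside some $V_i$ when its inequalities are made non-strict. Let $(P_\alpha,r_\alpha)$ be the pairs that occur; we may assume that there is at least one. As $|K^\times|$ is countable, a small change of the radii makes their classes multiplicatively independent modulo $|K^\times|$.

The set $\{|P_\alpha|=r_\alpha\}$ is then a single point $x_\alpha$. Indeed, over a completed algebraic closure it consists of the boundary points of the discs forming $\{|P_\alpha|\leq r_\alpha\}$, and these discs are conjugate. The $x_\alpha$ are distinct, because $|\calh(x)^\times|/|K^\times|$ has rational rank at most 1 for every $x$.

For a vector of signs $\epsilon=(\epsilon_\alpha)$ let $C_\epsilon$ be defined by $|P_\alpha|\leq r_\alpha$ if $\epsilon_\alpha=-$ and by $|P_\alpha|\geq r_\alpha$ if $\epsilon_\alpha=+$. Discard the empty $C_\epsilon$. Each remaining one meets a set of our finite cover, so satisfies its non-strict inequalities and lies in some $V_i$. Put $g_\epsilon=g_i$ for one such $i$. The point $x_\alpha$ lies in exactly two of these sets, whose sign vectors differ only at $\alpha$. We denote these vectors by $\alpha-$ and $\alpha+$.

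Choose $r_\alpha^-<r_\alpha<r_\alpha^+$ in $\sqrt{|K^\times|}$ and put
$$A_\alpha=\{r_\alpha^-\leq|P_\alpha|\leq r_\alpha^+\},\qquad A_\alpha^\pm=\{|P_\alpha|=r_\alpha^\pm\}.$$
Let $C'_\epsilon\subset C_\epsilon\subset C''_\epsilon$ be the strictly affinoid domains obtained by replacing each $r_\alpha$ by $r_\alpha^\pm$ so as to shrink, respectively enlarge, $C_\epsilon$. If the $r_\alpha^\pm$ are close enough to $r_\alpha$, compactness gives the following picture. The $A_\alpha$ are pairwise disjoint and avoid $0$ and $\infty$. The $C'_\epsilon$ are pairwise disjoint, and together with the $A_\alpha$ they cover $\calp_K$. Among them $A_\alpha$ meets only $C'_{\alpha-}$ and $C'_{\alpha+}$, in $A_\alpha^-$ and $A_\alpha^+$ respectively. Finally, $g_\epsilon$ is defined on
\begin{equation}\label{cover}
C''_\epsilon=C'_\epsilon\cup\coprod_{x_\alpha\in C_\epsilon}A_\alpha .
\end{equation}
By Lemma \ref{kollar} over $\calh(x_\alpha)$ and Lemma \ref{germ}, we may also assume that there are maps $H_\alpha:A_\alpha\to M^{\an}$ to a variety $M$ of very free curves such that $H_\alpha(0)=g_{\alpha-}$ and $H_\alpha(\infty)=g_{\alpha+}$. Here $H(\lambda)$ denotes the map to $X$ obtained by evaluating the family of curves $H$ at a function $\lambda$.

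\smallskip

{\em Step 2: a perturbed matching problem.} Given functions $\lambda_\alpha^\pm\in\calo(A_\alpha^\pm)$ of small norm, we look for maps $h_\epsilon:C'_\epsilon\to X^{\an}$ near $g_\epsilon$ and $H'_\alpha:A_\alpha\to M^{\an}$ near $H_\alpha$ such that
\begin{equation}\label{match}
h_{\alpha-}=H'_\alpha(\lambda_\alpha^-)\ \text{ on }A_\alpha^-,\qquad h_{\alpha+}=H'_\alpha(1/\lambda_\alpha^+)\ \text{ on }A_\alpha^+ .
\end{equation}
In the charts of Lemma \ref{tube} this is an equation $\Phi(u,\lambda)=0$, where $\Phi$ is a convergent power series between Banach spaces and $\Phi(0,0)=0$. Its derivative in $u$ at the origin is the map
$$\bigoplus_\epsilon\Gamma(C'_\epsilon,g_\epsilon^*T_X)\oplus\bigoplus_\alpha\Gamma(A_\alpha,H_\alpha^*T_M)\to\bigoplus_{\alpha,\pm}\Gamma(A_\alpha^\pm,g_{\alpha\pm}^*T_X)$$
sending $(u_\epsilon,w_\alpha)$ to $(u_{\alpha-}-d\ev_0(w_\alpha),\,u_{\alpha+}-d\ev_\infty(w_\alpha))$.

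This map is surjective. Indeed, by Tate's acyclicity theorem for the covers (\ref{cover}), every element of the target has the form $(u_{\alpha\pm}-w_\alpha^\pm)$ with $w_\alpha^\pm\in\Gamma(A_\alpha,g_{\alpha\pm}^*T_X)$. Since $M\to X\times X$ is smooth and $A_\alpha$ is affinoid, $(w_\alpha^-,w_\alpha^+)$ lifts to a section $w_\alpha$ of $H_\alpha^*T_M$. The open mapping theorem and successive approximation now show that (\ref{match}) has a solution for all small $\lambda$, and that it can be taken to tend to $(g_\epsilon,H_\alpha)$ as $\lambda\to 0$.

\smallskip

{\em Step 3: conclusion.} Let $\theta_\alpha$ be a constant multiple of a power of $P_\alpha$ such that $|\theta_\alpha|<1$ on $A_\alpha^-$ and $|\theta_\alpha|>1$ on $A_\alpha^+$. Solve (\ref{match}) for $\lambda_\alpha^-=\theta_\alpha^n$ and $\lambda_\alpha^+=\theta_\alpha^{-n}$, with $n$ large. Then the maps $h_\epsilon$ on $C'_\epsilon$ and $H'_\alpha(\theta_\alpha^n)$ on $A_\alpha$ glue to a morphism $\gamma:\calp_K\to X^{\an}$, which is algebraic by GAGA. As $R$-equivalence classes are open, for $n$ large $\gamma(0)$ and $\gamma(\infty)$ are $R$-equivalent to the values at $0$ and $\infty$ of the corresponding $g_\epsilon$. By the hypothesis at $x=0$ and $x=\infty$, these values are $R$-equivalent to $g_i(0)$ and $g_j(\infty)$.
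\end{proof}

\section{Multiplicative congruences}\label{seccong}

For $K$ admissible and $N\geq 1$ put
$$\Delta_N(K)=p^{N\Z}\cdot\{u\in K\mid |u-1|<|p|^N\}.$$
A {\em modulus} on a $k$-variety $Y$ is a pair $\Sigma=(S,N)$, where $N\geq 1$ and $S$ is a finite set of pairs $(U,g)$ with $U\subset Y$ open and $g\in\calo(U)$. For $\xi,\xi'\in Y(K)$ we write $\xi\equiv_\Sigma\xi'$ if for each $(U,g)\in S$ either neither point lies in $U$, or both do and $g(\xi')\in g(\xi)\Delta_N(K)$. This is an equivalence relation, and it is preserved by extensions of $K$. Moduli can be pulled back along morphisms. They form a directed set for inclusion of $S$ and divisibility of $N$.

We shall prove the existence of moduli with a given property by contradiction, always in the same way. We choose a counterexample over a field $K_\iota$ for each modulus $\iota$, and an ultrafilter on the set of moduli that contains all sets $\{\iota\geq\iota_0\}$. Limits and the words `almost all' refer to this ultrafilter. Let $\bK$ be the ultraproduct of the $K_\iota$, so that $Y(\bK)$ is the ultraproduct of the $Y(K_\iota)$. Let $\Z^*$ be the ultrapower of $\Z$, and let $\bp\in\bK$ be given by the residue characteristics of the $K_\iota$.

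The elements of $\bK$ of bounded absolute value form a valuation ring $\calo$ containing $k$. Its maximal ideal $\m$ consists of the elements whose absolute value tends to $0$. It is henselian, being a localization of the ultraproduct of the valuation rings of the $K_\iota$. The map $\nu\mapsto\bp^\nu$ identifies its value group with $\Gamma=\Z^*/\Z$, a nonzero ordered $\Q$-vector space. We write $v$ for the valuation. Set
$$D=\bigcap_{N\geq 1}N\Z^*,\qquad\Delta=\bp^D\times(1+\m)\subset\bK^\times.$$
Both groups are uniquely divisible, $D$ injects into $\Gamma$, and $\Delta\cap\calo^\times=1+\m$. Moreover, $D$ is dense in $\Gamma$ for the order topology: if $h\in\Z^*$ exceeds all ordinary integers, so does the largest $n\in\Z^*$ with $n!\leq h$, and then $n!\,\Z^*\subset D$.

For $\xi,\xi'\in Y(\bK)$ we write $\xi\equiv\xi'$ if for every $\Sigma$ we have $\xi_\iota\equiv_\Sigma\xi'_\iota$ for almost all $\iota$. This means that $\xi$ and $\xi'$ lie over the same point of the scheme $Y$, say with residue field $F$, and that $g(\xi')/g(\xi)\in\Delta$ for all $g\in F^\times$.

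\begin{lemma}\label{samered}
If $\xi\equiv\xi'$, the two embeddings $F\to\bK$ induce the same valuation ring of $F$ and the same map from it to $\calo/\m$. Hence on any projective model of $F$ they define $\calo$-points that are congruent modulo $\m$.
\end{lemma}

\begin{proof}
Suppose $g(\xi)\in\m$ and put $a=g(\xi')$. Then $1+a$ and $1-a$ lie in $\Delta$. If $a\notin\calo$, their quotient is a unit congruent to $-1$. If $a\in\calo^\times$, one of them is a unit not congruent to $1$. Both cases are impossible, so $a\in\m$. By symmetry the valuation rings agree. For a unit $g$ we then have $g(\xi')/g(\xi)\in\Delta\cap\calo^\times=1+\m$.
\end{proof}

The next lemma provides coordinates in which a morphism is monomial.

\begin{lemma}\label{chart}
Let $Z_0\to B_0$ be a dominant morphism of integral $k$-varieties, $U_0\subset Z_0$ a dense open subset, and $\xi\in Z_0(\bK)$ a point over the generic point. There exist
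\begin{itemize}
\item a morphism $h:Z\to Y$ of smooth projective varieties, birational to $Z_0\to B_0$;
\item an open subset $Y_1\subset Y$ with an \'etale map $(y_1,\dots,y_m):Y_1\to\A^m$;
\item an affine variety $W$ with an \'etale map $t=(t_1,\dots,t_n):W\to\A^n$;
\item a morphism $\pi:W\to h^{-1}(Y_1)$ with a section $\sigma$ over an open subset $Z_1$ such that $\xi\in Z_1(\calo)$,
\end{itemize}
and an integer $s\leq n-m$, with the following properties, where $\zeta=\sigma(\xi)$.
\begin{enumerate}
\item[(a)] We have $0\neq t_i(\zeta)\in\m$ for $i\leq s$, and $t_i$ is invertible on $W$ for $i>s$.
\item[(b)] We have $y_j\circ h\circ\pi=t_{s+j}\prod_{i\leq s}t_i^{a_{ji}}$ for some integers $a_{ji}$.
\item[(c)] The set $W^\circ=\{t_1\cdots t_s\neq 0\}$ is mapped by $\pi$ into an open subset $U\subset Z$ that is identified with an open subset of $U_0$. The image in $B_0$ of a point of $U$ is determined by its image in $Y$.
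\end{enumerate}
\end{lemma}

\begin{proof}
After shrinking and compactifying we may assume that $Z_0$ and $B_0$ are projective. Weak toroidalization (\cite{adk}, Theorem 1.1) gives smooth projective modifications $Z\to Z_0$ and $Y\to B_0$, a morphism $h:Z\to Y$ compatible with them, and strict normal crossings divisors on $Z$ and $Y$ for which $h$ is toroidal. The complement $U$ of the divisor on $Z$ embeds as an open subset in $U_0$. Being toroidal, $h$ maps $U$ into the complement of the divisor on $Y$, and $h^*\Omega^1_Y(\log)\to\Omega^1_Z(\log)$ is injective on every fibre.

Let $\omega\in Z$ be the image of the closed point under $\xi\in Z(\calo)$, and let $w_1,\dots,w_s$ be local equations of the boundary components through $\omega$. Take local equations of the boundary components through $h(\omega)$ and complete them by units to \'etale coordinates $y_1,\dots,y_m$. Near $\omega$ we have $y_j\circ h=u_j\prod w_i^{a_{ji}}$ with units $u_j$. On $Z\times\G_m^s$, with coordinates $\tau_i$ on the second factor, put
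$$t_i=w_i/\tau_i\quad(i\leq s),\qquad t_{s+j}=u_j\prod_i\tau_i^{a_{ji}}\quad(j\leq m).$$
At the point $(\omega,1)$ we have $dt_i=dw_i$ for $i\leq s$. The quotient of the fibre of $\Omega^1$ by these elements is identified with the fibre of $\Omega^1_Z(\log)$ at $\omega$ by $d\tau_i\mapsto d\log w_i$, and this sends $d\log t_{s+j}$ to $h^*d\log y_j$. So $dt_1,\dots,dt_{s+m}$ are independent at $(\omega,1)$. Complete $t_1,\dots,t_{s+m}$ by units to \'etale coordinates on a small affine neighbourhood $W$ of $(\omega,1)$. Let $\pi$ be the projection and $\sigma=({\rm id},1)$.
\end{proof}

We shall often use Hensel's lemma in the following form. If $\calo'$ is a henselian valuation ring dominating $\calo$, with maximal ideal $\m'$, then $t$ maps the points of $W(\calo')$ congruent to $\zeta$ bijectively onto $t(\zeta)+\m'^{\,n}$. The same holds for the coordinates on $Y_1$.

\begin{lemma}\label{abh}
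In this situation let $C\to W^\circ$ be a finite \'etale cover of degree $\delta$, and put $e=\delta!$. Let $L$ be the fraction field of $\calo'$, and let $\eta\in W(\calo')$ be congruent to $\zeta$, with $t_i(\eta)/t_i(\zeta)\in L^{\times e}$ for $i\leq s$. Then the fibres of $C$ over the points $\eta,\zeta\in W^\circ(L)$ are isomorphic.
\end{lemma}

\begin{proof}
Choose a subfield $\ell\supset k$ of $\calo'$ that maps isomorphically onto the residue field. Both points factor through the henselization $A$ of $W_\ell$ at their common reduction. By Abhyankar's lemma (\cite{sga1}, Expos\'e XIII, 5.2 and 5.3), the pullback of $C$ to $A[1/t_1\cdots t_s]$ is split by adjoining $t_1^{1/e},\dots,t_s^{1/e}$ and a finite Galois extension $\ell'|\ell$ containing $\mu_e$. It is thus associated with a torsor under $\mu_e^s\rtimes{\rm Gal}(\ell'|\ell)$. The fibres of this torsor at $\eta$ and $\zeta$ are isomorphic: multiply $t_i^{1/e}$ by an $e$-th root of $t_i(\eta)/t_i(\zeta)$ in $L$.
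\end{proof}

The following is a version of Denef's Tameness Theorem \cite{denefak} for our congruences, and we follow his method of proof. It is closely related to Basarab's quantifier elimination \cite{bas}.

\begin{prop}\label{transport}
Let $T\to B$ be a morphism of $k$-varieties and $\Sigma$ a modulus on $T$. There is a modulus $\Sigma'$ on $B$ with the following property. If $K$ is admissible, $\xi\in T(K)$ lies over $b\in B(K)$ and $b'\equiv_{\Sigma'}b$, then there is $\xi'\in T(K)$ over $b'$ with $\xi'\equiv_\Sigma\xi$.
\end{prop}

\begin{proof}
If not, we obtain $\xi\in T(\bK)$ over $b\in B(\bK)$ and a point $b'\equiv b$ such that no $\xi'_\iota$ exists for any $\iota$. Let $Z_0\subset T$ and $B_0\subset B$ be the reduced closures of the images of $\xi$ and $b$. The open sets occurring in $\Sigma$ that do not contain $\xi$ are disjoint from $Z_0$. Choose a dense open $U_0\subset Z_0$ contained in all the others, on which each of the corresponding functions is either zero or invertible. Apply Lemma \ref{chart}.

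By Lemma \ref{samered}, $b$ and $b'$ define congruent points of $Y_1(\calo)$. Write $y_j(b')/y_j(b)=\bp^{\mu_j}u_j$ with $\mu\in D^m$ and $u_j\in 1+\m$. Let $A=(a_{ji})$ and $\beta=(v(t_i(\zeta)))_{i\leq s}\in\Gamma_{>0}^s$. Then $v(y(b))=A\beta$ and $v(y(b'))=A\beta+\mu$.

By Fourier--Motzkin elimination, $A\Gamma_{>0}^s$ is defined in $\Gamma^m$ by finitely many homogeneous linear equations and strict inequalities with integer coefficients. Applied to $v(y)$, each of them says that some Laurent monomial in the $y_j$ lies in $\calo^\times$ or in $\m$. By Lemma \ref{samered} these conditions hold at $b'$ because they hold at $b$. Hence $A\beta+\mu=A\beta'$ for some $\beta'\in\Gamma_{>0}^s$.

In particular $\mu\in A\Gamma^s\cap D^m=AD^s$. As $D$ is dense in $\Gamma$, the solutions of $A\nu=\mu$ in $D^s$ are then dense among those in $\Gamma^s$. Taking one close to $\beta'-\beta$, we get $\nu\in D^s$ with $A\nu=\mu$ and $\beta+\nu\in\Gamma_{>0}^s$.

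Let $\eta\in W(\calo)$ be the point congruent to $\zeta$ whose coordinates are obtained from those of $\zeta$ by multiplying $t_i$ by $\bp^{\nu_i}$ for $i\leq s$ and $t_{s+j}$ by $u_j$ for $j\leq m$. By (b), the congruent points $h\pi(\eta)$ and $b'$ have the same coordinates, so they are equal. Thus $\xi'=\pi(\eta)\in U_0(\bK)$ lies over $b'$. If $g$ is invertible on $U_0$, then near the reduction of $\zeta$ the function $g\circ\pi$ is a unit times a Laurent monomial in $t_1,\dots,t_s$. Hence $g(\xi')/g(\xi)\in\Delta$. It follows that $\xi'_\iota\equiv_\Sigma\xi_\iota$ for almost all $\iota$, a contradiction.
\end{proof}

\section{The general statement}\label{secgen}

Throughout this section $f:X\to B$ is a family of rationally connected varieties over $k$. We first compare points in one fibre. We join them by a path in a torus whose zeros and poles have large residue field, a device familiar from Yanchevskii's work on conic bundles \cite{yan}.

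\begin{prop}\label{key}
There is a modulus $\Sigma$ on $X$ such that for every admissible $K$ and every $b\in B(K)$, any two points $\xi\equiv_\Sigma\xi'$ of $X_b(K)$ are $R$-equivalent on $X_b$.
\end{prop}

\begin{proof}
If not, we obtain $\xi\equiv\xi'$ in $X(\bK)$, over one point $b\in B(\bK)$, such that $\xi_\iota$ and $\xi'_\iota$ are never $R$-equivalent on $X_{b_\iota}$. Let $Z_0\subset X$ and $B_0\subset B$ be the reduced closures of the images of $\xi$ and $b$.

\smallskip

{\em Step 1: a cover that controls $R$-equivalence.} Choose a closed point of the fibre of $f$ over the generic point of $B_0$. It spreads out to a multisection $B_1$, finite \'etale over a dense open subset of $B_0$. Over an algebraically closed field any two points of a fibre lie on a rational curve. So for a small dense open $U_0\subset Z_0$ there are a finite \'etale surjection $C\to U_0\times_{B_0}B_1$ and a $B$-morphism $C\times\P^1\to X$ whose restrictions to $0$ and $\infty$ are the two projections. We may assume that $C$ is finite \'etale over $U_0$. For every field $L\supset k$ we deduce:

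\smallskip
\noindent $(*)$ {\em Two points of $U_0(L)$ in the same fibre of $f$, over both of which $C$ splits completely, are $R$-equivalent in that fibre.}
\smallskip

\noindent Indeed, both are joined over $L$ to every point of $B_1$ in that fibre.

Apply Lemma \ref{chart}, and let $e$ be as in Lemma \ref{abh} for the pullback of $C$ to $W^\circ$. Let $\bK'|\bK$ be a finite extension that splits the fibre of $C$ over $\xi$. Since $\calo$ is henselian of residue characteristic 0 with divisible value group, this extension is unramified. So $\bK'=\bK[z]/(Q)$, where $Q\in\calo[z]$ is monic of some degree $d$, has separable reduction, and satisfies $Q(0)\neq 0$.

\smallskip

{\em Step 2: a path in the torus.} By Lemma \ref{samered} the point $\zeta'=\sigma(\xi')$ is congruent to $\zeta$. The ratios $\rho_i=t_i(\zeta')/t_i(\zeta)$ lie in $\Delta$, and in $1+\m$ for $i>s$. Let $\Lambda\subset\Z^n$ be the kernel of the matrix of exponents of the monomials in (b). As $h(\xi)=h(\xi')$, we have $\rho\in\Lambda\otimes\Delta$. Thus $\rho=\bp^\nu u$ with $\nu\in\Lambda\otimes D$ and $u\in\Lambda\otimes(1+\m)$, and $\nu_i=0$ for $i>s$.

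Consider the cone of those $\lambda\in\Lambda\otimes\Q$ such that $\lambda_i\geq 0$ whenever $\nu_i\geq 0$ and $\lambda_i\leq 0$ whenever $\nu_i\leq 0$. It is generated by finitely many integral vectors. By Fourier--Motzkin elimination, $\nu$ is a combination of them with coefficients in $D_{\geq 0}$. As $\Delta$ is divisible, we can therefore write $\rho$ as a finite product
$$\rho=\prod_\alpha c_\alpha^{\,de\lambda_\alpha},\qquad\lambda_\alpha\in\Lambda,$$
where for each $\alpha$ either $c_\alpha\in 1+\m$, or $c_\alpha\in\bp^{D_{\geq 0}}$ and $\lambda_\alpha$ lies in the cone. Here $c^\lambda$ stands for $(c^{\lambda_1},\dots,c^{\lambda_n})$. Define
$$\varphi(z)=\prod_\alpha\left(\frac{Q(c_\alpha z)}{Q(z)}\right)^{e\lambda_\alpha}\in\G_m^n(\bK(z)).$$
Then $\varphi(0)=1$ and $\varphi(\infty)=\rho$.

Let $\bL$ be an ultraproduct of admissible extensions of the $K_\iota$, with ring of bounded elements $\calo_{\bL}$ and maximal ideal $\m_{\bL}$. We claim that
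\begin{equation}\label{small}
t(\zeta)\varphi(z)\in t(\zeta)+\m_{\bL}^{\,n}\quad\text{for all }z\in\bL,\text{ if $Q$ has no root in }\bL.
\end{equation}
Indeed, $Q$ then has no root in the residue field, so $v(Q(z))=d\min(0,v(z))$. For $c\in 1+\m$ it follows that $Q(cz)/Q(z)\in 1+\m_{\bL}$. For $v(c)\geq 0$ it follows that $0\leq v(Q(cz)/Q(z))\leq dv(c)$. By the definition of the cone, $\varphi_i(z)\in 1+\m_{\bL}$ for $i>s$, while for $i\leq s$ the valuation of $\varphi_i(z)$ lies between $0$ and $\nu_i$. In the latter case $v(t_i(\zeta)\varphi_i(z))$ lies between $v(t_i(\zeta))$ and $v(t_i(\zeta'))$, which are both positive. This proves (\ref{small}).

\smallskip

{\em Step 3: return to the fields $K_\iota$.} Choose representatives $Q_\iota$, $c_{\alpha,\iota}$ and $\zeta_\iota$, and define $\varphi_\iota$ by the same formula. All that follows holds for almost all $\iota$. Let $V'_\iota\subset\calp_{K_\iota}$ be the set of points $x$ such that $Q_\iota$ has a root in $\calh(x)$. It is open by Lemma \ref{germ}. Consider the function
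$$r_\iota(x)=\|t(\zeta_\iota)\varphi_\iota(x)-t(\zeta_\iota)\|,$$
defined where no coordinate of $\varphi_\iota$ has a zero or a pole. For any choice of points $x_\iota\notin V'_\iota\cup\{\infty\}$ we have $r_\iota(x_\iota)\to 0$, by (\ref{small}) for the ultraproduct of the $\calh(x_\iota)$. Also $r_\iota(\infty)\to 0$. Hence there are real numbers $\varepsilon_\iota>0$ tending to $0$ such that the open set $V_\iota=\{r_\iota<\varepsilon_\iota\}$ contains $0$, $\infty$ and the complement of $V'_\iota$.

Present $W$ over $\A^n$ by as many equations as unknowns, with invertible Jacobian. As $\zeta\in W(\calo)$, the Taylor coefficients of these equations at $\zeta_\iota$ and the inverse of the Jacobian are bounded independently of $\iota$. The inverse function theorem thus gives analytic sections $\psi_\iota$ of $t$ through $\zeta_\iota$, on polydiscs about $t(\zeta_\iota)$ of a fixed radius and with a fixed Lipschitz constant. So we can define
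$$g_\iota=\pi\circ\psi_\iota\big(t(\zeta_\iota)\varphi_\iota\big):V_\iota\to (U_0)_{K_\iota}^{\an},$$
and $g_\iota(0)=\xi_\iota$.

Choose any points $x_\iota\in V_\iota$, and let $\bL$ be the ultraproduct of the $\calh(x_\iota)$. Then $(g_\iota(x_\iota))=\pi(\eta)$, where $\eta\in W(\calo_{\bL})$ is congruent to $\zeta$ and $t(\eta)=t(\zeta)\cdot(\varphi_\iota(x_\iota))$. We make three observations.
\begin{itemize}
\item As the $\lambda_\alpha$ lie in $\Lambda$, the congruent points $h\pi(\eta)$ and $h(\xi)$ have the same coordinates. So they are equal, and $\pi(\eta)\in X_b(\bL)$.
\item If all $x_\iota$ equal $\infty$, then $t(\eta)=t(\zeta')$. So $\eta=\zeta'$ and $\pi(\eta)=\xi'$.
\item If almost all $x_\iota$ lie in $V'_\iota$, then $\bK'$ embeds in $\bL$, so $C$ splits completely over $\xi\in U_0(\bL)$. The coordinates of $\varphi$ are $e$-th powers, so by Lemma \ref{abh} it also splits completely over $\pi(\eta)$. By $(*)$ these two points are $R$-equivalent in $X_b(\bL)$.
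\end{itemize}
Since the $x_\iota$ were arbitrary, for almost all $\iota$ the following holds. The map $g_\iota$ takes its values in $X_{b_\iota}$, it satisfies $g_\iota(\infty)=\xi'_\iota$, and $g_\iota(x)$ is $R$-equivalent to $\xi_\iota$ over $\calh(x)$ for every $x\in V_\iota\cap V'_\iota$. Apply Theorem \ref{glue} to $g_\iota$ on $V_\iota$ and the constant map $\xi_\iota$ on $V'_\iota$. It shows that $\xi_\iota$ and $\xi'_\iota$ are $R$-equivalent, a contradiction.
\end{proof}

We can now compare different fibres. Proposition \ref{transport} can move curves of bounded degree from one fibre to another. To move an arbitrary curve we move its germs and glue them again. This is why we needed all admissible fields, and not only the $p$-adic ones.

\begin{theo}\label{general}
There are moduli $\Sigma$ on $X$ and $\Sigma'$ on $B$ with the following property. Let $K$ be admissible and let $b\equiv_{\Sigma'}b'$ in $B(K)$. Then for every $\xi\in X_b(K)$ there is $\xi'\in X_{b'}(K)$ with $\xi'\equiv_\Sigma\xi$, and $\xi\mapsto\xi'$ induces a well-defined bijection
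$$X_b(K)/R\cong X_{b'}(K)/R.$$
\end{theo}

\begin{proof}
Take $\Sigma=(S,N)$ as in Proposition \ref{key} and $l$ as in Corollary \ref{loops}. Let $M\to B$ be the variety of very free curves of degree at most $l$ in the fibres of $f$. Take $\Sigma'$ as in Proposition \ref{transport} for $M\to B$ and the union of the pullbacks of $\Sigma$ by $\ev_0$ and $\ev_\infty$.

Let $L$ be an admissible extension of $K$ and $\xi\in X_b(L)$. Call $\xi'\in X_{b'}(L)$ a {\em companion} of $\xi$ if $\xi'\equiv_\Sigma\xi$. Companions exist because $\xi\in\ev_0(M_b(L))$, and any two of them are $R$-equivalent by Proposition \ref{key}. We obtain maps
$$\tau:X_b(L)\to X_{b'}(L)/R$$
compatible with extensions of $L$. By the choice of $\Sigma'$,
\begin{equation}\label{bounded}
\tau(\gamma(0))=\tau(\gamma(\infty))\quad\text{for all }\gamma\in M_b(L).
\end{equation}
It suffices to prove the same equality for an arbitrary morphism $\gamma:\P^1_K\to X_b$. Indeed, $\tau$ then factors through $X_b(K)/R$, and exchanging $b$ and $b'$ gives an inverse.

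By Theorem \ref{glue} it is enough to find, for each $x\in\calp_K$, an analytic map $g$ from a neighbourhood of $x$ to $X_{b'}$ such that $g(x')$ represents $\tau(\gamma(x'))$ for all $x'$ in that neighbourhood.

Suppose first that $x$ lies over the generic point of $\P^1_K$. Choose a companion $\xi'$ of $\gamma(x)$. In the reduced closure of its image in $X_{b'}$ choose a smooth dense open subset $T$ on which every function of $S$ that is defined at $\xi'$ is defined, and is either zero or invertible. The companions of $\gamma(x)$ form a nonempty open subset of $T(\calh(x))$. By Lemma \ref{germ} one of them is the value of a germ $g$ of map to $T$. Now let $(U,u)\in S$. If $\gamma(x)\notin U$, then both $\gamma(\P^1)$ and $T$ avoid $U$. Otherwise, near $x$ the functions $u\circ\gamma$ and $u\circ g$ are either both identically zero or both invertible. In the latter case their ratio lies in $\Delta_N$ at $x$, and this is an open condition on $\calp_K$. So $g(x')$ is a companion of $\gamma(x')$ for all $x'$ near $x$.

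Suppose next that $x$ is a closed point of $\P^1_K$, with residue field $E$. The henselian local ring of $\calp_K$ at $x$ contains $E$, so $E$-points of varieties define germs at $x$. Let $\xi=\gamma(x)$, and let $g$ be the germ defined by a companion of $\xi$ over $E$. The germ $(\gamma,\xi)$ of map to $X_b\times X_b$ has value $(\xi,\xi)$ at $x$, and this value lifts to $M_b(E)$ by the choice of $l$. By Lemma \ref{germ} the germ lifts to $M_b$. So (\ref{bounded}) gives $\tau(\gamma(x'))=\tau(\xi)$ over $\calh(x')$ for all $x'$ near $x$, and $g(x')$ represents this class.
\end{proof}

\section{$p$-adic base fields}\label{secpadic}

Let $K$ be an extension of $\Q_p$ of finite degree $d$. Then $\Delta_N(K)$ has index at most $dNp^{(N+1)d}$ in $K^\times$. In particular it contains $K^{\times n}$ for some $n$. Hence for every modulus $\Sigma=(S,N)$ on a variety $Y$ the classes of $\equiv_\Sigma$ in $Y(K)$ are semi-algebraic, and their number is at most
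\begin{equation}\label{count}
\left(2+dNp^{(N+1)d}\right)^{|S|}\leq p^{(2N+2)|S|d}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $\Sigma$ and $\Sigma'$ as in Theorem \ref{general}, and let the $B_i$ be the classes of $\equiv_{\Sigma'}$ in $B(k)$. Fix $b_i\in B_i$. Each $R$-equivalence class of $X_{b_i}(k)$ is a union of classes of $\equiv_\Sigma$ in that fibre, so there are finitely many. Let $X_{ij}$ be the set of points over $B_i$ that are congruent modulo $\Sigma$ to a point of the $j$-th class. This set is semi-algebraic. All the assertions now follow from Theorem \ref{general}, applied to $k$ and to its finite extensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \cite{kmm}, smooth Fano varieties of dimension $n$ in characteristic 0 are rationally connected and form a bounded family. So a fixed multiple of the anticanonical class embeds each of them, over its own base field, with one of finitely many Hilbert polynomials. They are therefore fibres over rational points of a single family of rationally connected varieties over $\Q$, whose base is open in a finite union of Hilbert schemes. Apply Proposition \ref{key} with $k=\Q$ to this family, and use (\ref{count}).
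\end{proof}

\begin{proof}[Proof of Corollary \ref{cordens}]
The smooth hypersurfaces in question are Fano. By Theorem \ref{main1} the set of forms considered is semi-algebraic, and it is empty for $r$ large. A semi-algebraic subset of $\Z_p^N$ has rational measure by Denef's theorem \cite{denefrat}.
\end{proof}

We end with the example. It is adapted from a construction of Koll\'ar over $\Q(t)$ (\cite{kolspec}, Example 24), with norm forms in place of sums of squares.

\begin{proof}[Proof of Proposition \ref{example}]
Let $\varpi$ be a uniformizer of $k$. Choose a plane elliptic curve $E=\{c(x_0,x_1,x_2)=0\}$ with smooth reduction $\bar E$ such that $|\bar E(\F_q)|\geq q+1$. This is possible because any elliptic curve over $\F_q$ or its quadratic twist has that many points. Let ${\rm Nrd}(w_1,\dots,w_9)$ be the reduced norm of a central division algebra $\mathcal D$ of degree 3 over $k$, and put
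$$F=c(x)^2-\varpi\,{\rm Nrd}(w)^2.$$
View $E$ inside $\{w=0\}\subset\P^{11}$. By Bertini's theorem there is a smooth sextic $\{G=0\}$ containing $E$. Let $X_t=\{F+tG=0\}$. All but finitely many $X_t$ are smooth, all contain $E$, and $X_0(k)=E(k)$.

(1) Consider the segment of $\calp_k$ formed by $0$, $\infty$ and the Gauss points $x_r$ of radius $0<r<\infty$. The Gauss norms on $\mathcal D[z]$ and on $k(\sqrt\varpi)[z]$ are multiplicative. So $\mathcal D$ and $k(\sqrt\varpi)$ remain division algebras over $\calh(x_r)$, with absolute values given by these norms. Hence there is $\delta>0$ such that
$$|F(x,w)|\geq\delta\max(|c(x)|^2,\|w\|^6)$$
over the completed residue field of every point of the segment. For small $t$, every point of $X_t$ over such a field therefore reduces to a point of $\bar E$. The residue field is $\F_q$ or a rational function field over it, so the reduction lies in $\bar E(\F_q)$.

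A morphism $\gamma:\P^1\to X_t$ thus maps the segment into the disjoint union of the open residue classes of the points of $\bar E(\F_q)$. The segment is connected, so $\gamma(0)$ and $\gamma(\infty)$ have the same reduction. We obtain a map $X_t(k)/R\to\bar E(\F_q)$, which is surjective because $E\subset X_t$.

(2) The set $E(k)$ is infinite, while $|X_t(k)/R|$ is bounded for smooth $X_t$ by Theorem \ref{main1}. By the pigeonhole principle, two distinct points $x,x'\in E(k)$ are $R$-equivalent on $X_{t_n}$ for some sequence of nonzero $t_n\to 0$. Suppose that for infinitely many $n$ they are joined by chains of bounded total degree. Then they are joined by a chain on $X_t$ over an ultrapower $\bK$ of $k$, with $t\in\m$ in the notation of Section \ref{seccong}. Here $\calo/\m=k$, as $k$ is locally compact.

Write a link of this chain as $\sum a_jz^j$ with $a_j\in\bK^{12}$, and consider the Newton polygon of the points $(j,v(a_j))$. Let $j<j'$ be consecutive vertices. As $\Gamma$ is divisible, we can rescale $z$ and the whole polynomial so that all coefficients lie in $\calo^{12}$ and both $a_j$ and $a_{j'}$ have nonzero reduction. The reduction is a rational map from $\P^1_k$ to $X_0$. It is constant, because $X_0(k)=E(k)$. So $a_j$ and $a_{j'}$ have the same reduction in $\P^{11}(k)$. Going along the polygon, we see that the two ends of the link have the same reduction. Hence $x=x'$, a contradiction.
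\end{proof}

\begin{rema}\rm
The moduli above come from ultraproduct arguments, so the proof gives no value for $c(n)$. It also uses characteristic 0, through toroidalization and Abhyankar's lemma, and we do not know the answers to Questions \ref{ques} over $\F_q((t))$.
\end{rema}

\end{document}
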